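\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{mathrsfs}
\usepackage{amssymb, amsmath}
\usepackage{enumitem}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\del}{\partial}
\newcommand{\fhi}{\varphi}
\newcommand{\hW}{\widehat{W}}
\DeclareMathOperator{\hgt}{ht}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\begin{document}

\title[Simplicial volume of Davis and special manifolds]{The simplicial volume of Davis manifolds\\ and of special aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov conjectured that a closed aspherical manifold of zero simplicial volume has zero $L^2$-Betti numbers. We prove this for all manifolds produced by the Davis reflection trick and for all manifolds with virtually compact special fundamental group. For the latter groups, we determine in every degree the homology classes of zero $\ell^1$-seminorm.
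\end{abstract}

\maketitle

\section{Introduction}
Few consequences are known to follow from the vanishing of the simplicial volume $\|M\|$ of a closed aspherical manifold $M$. Gromov asked whether it forces the Euler characteristic to vanish, and conjectured that it even forces all $L^2$-Betti numbers to vanish (\cite[\S8.A]{Gromov93}, \cite[Conj.~14.1]{Lueck}; see~\cite{LMR} for a survey). We do not settle this in general. We settle it for two large classes of manifolds, one of which is the standard source of exotic aspherical examples.

\begin{thm}\label{thm:main}
Let $M$ be a closed aspherical manifold. Suppose that $M$ is a Davis manifold or that $\pi_1(M)$ is virtually compact special.

If $\|M\|=0$, then all $L^2$-Betti numbers of $M$ vanish. In particular, $\chi(M)=0$.
\end{thm}

A group is \textbf{virtually compact special} if some subgroup of finite index is the fundamental group of a compact non-positively curved cube complex which is special in the sense of Haglund--Wise~\cite{HW}. By a \textbf{Davis manifold} we mean any output of the reflection trick (\cite{Davis83}, \cite[\S11.1]{DavisBook}). One starts with a compact aspherical manifold $N$ and a flag triangulation $L$ of its non-empty boundary. One glues copies of $N$, indexed by the right-angled Coxeter group of $L$, along the cells dual to the vertices of $L$, and divides by a torsion-free subgroup of finite index. Nothing is assumed about $\pi_1(N)$; it need not be residually finite nor have a solvable word problem.

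In most cases where the conjecture was known, one knows beforehand whether $\|M\|$ vanishes. For instance, $\|M\|$ is positive if $\pi_1(M)$ is hyperbolic and $\dim M\geq 2$~\cite{Mineyev}, whereas an amenable open cover of multiplicity at most $\dim M$ makes both $\|M\|$ and the $L^2$-Betti numbers vanish~\cite{Gromov82, Sauer}. An exception is the theorem of Kim--Wan~\cite{KW} on the Euler characteristic of non-positively curved Riemannian $4$-manifolds.

\medskip
Theorem~\ref{thm:main} allows one to prove that a simplicial volume is positive by counting simplices.

\begin{cor}\label{cor:Davis}
Let $M$ be a Davis manifold built from $(N,L)$ and let $f_i$ be the number of $i$-simplices of $L$. If $\chi(N)+\sum_{i\geq 0} (-1/2)^{i+1} f_i$ is non-zero, then $\|M\|>0$.
\end{cor}

The case where $N$ is a ball is the subject of Milizia's article~\cite{Milizia}. To our knowledge, it was open already for triangulations of the $3$-sphere.

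\medskip
Behind Theorem~\ref{thm:main} lies a converse to Gromov's principle that amenability makes the $\ell^1$-seminorm vanish. For a set $X$, let $\sC_*(X)$ be the usual chain complex of real vector spaces in which $\sC_n(X)$ has basis $X^{n+1}$. For a group $G$, let $\Omega(G)$ be the set of all left cosets of finitely generated abelian subgroups of $G$. Since $\sC_*(\Omega(G))$ is a resolution of $\RR$, passing to coinvariants gives a canonical map
\begin{equation}\label{eq:can}
\HH_n(G,\RR)\longrightarrow \HH_n\big(\sC_*(\Omega(G))_G\big).
\end{equation}

\begin{thm}\label{thm:null}
Let $G$ be a virtually compact special group. A class in $\HH_n(G,\RR)$ has zero $\ell^1$-seminorm if and only if it lies in the kernel of~\eqref{eq:can}.
\end{thm}

The ``if'' part is classical and holds for all groups. For hyperbolic groups, the ``only if'' part follows from~\cite{Mineyev}. The dual statement describes the image of bounded cohomology in ordinary cohomology.

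\begin{cor}\label{cor:bounded}
Let $G$ be a virtually compact special group. A class in $\HH^n(G,\RR)$ is bounded if and only if it comes from a $G$-invariant cocycle $\Omega(G)^{n+1}\to\RR$, bounded or not.

In particular, the space of bounded classes is spanned by rational classes.
\end{cor}

Our starting point is the idea of Bucher and Monod~\cite{BM}. They project all chains on a tree, by a bounded equivariant chain map, onto the \emph{aligned} chains, where amenability can be used. We construct such a projection for right-angled Coxeter groups, with cosets of proper parabolic subgroups in the role of lines. Two new difficulties arise: parabolic subgroups are not amenable, and the projection is unbounded in degree one. We overcome them together by an induction on parabolic subgroups, in which cyclic subgroups serve at each step to repair degree one.

\section{The complex of confined chains}\label{sec:confined}
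We give $\sC_n(X)$ the $\ell^1$-norm, and call a graded map bounded if it is bounded in each degree. Coning to a point provides a bounded contracting homotopy of the augmented complex $\sC_*(X)$.

Let $\Lambda$ be a locally finite simplicial graph with vertex set $S\neq\varnothing$. Let $\pi$ be a torsion-free group acting on $\Lambda$, freely and with finitely many orbits on $S$; thus $\pi$ is trivial exactly when $\Lambda$ is finite. Let $W$ be the right-angled Coxeter group of $\Lambda$ and $W_T$ the subgroup generated by $T\subseteq S$. The group $\hW=W\rtimes\pi$ acts on the Cayley graph of $W$. We call $T$ a \textbf{join}, and write $T=T_1*T_2$, if $T$ is the disjoint union of non-empty sets $T_1,T_2$ such that every element of $T_1$ is adjacent to every element of $T_2$.

The Cayley graph of $W$ is the $1$-skeleton of a CAT(0) cube complex, and we use the standard language of walls, medians and gates~\cite{DavisBook, Roller}. Each wall has a \emph{label} in $S$. Walls that cross have adjacent labels, and the converse holds for walls dual to two edges with a common vertex. The \textbf{support} of a non-empty set $F\subseteq W$ is the set $T$ of labels of the walls that cut $F$. The smallest parabolic coset containing $F$ is then a coset of $W_T$; such cosets are convex. Since a non-empty finite subset of $S$ has trivial stabiliser in $\pi$, we have:
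\begin{equation}\label{eq:stab}
\text{\itshape the stabiliser in $\hW$ of a set with finite non-empty support is contained in $W$.}
\end{equation}
In particular, $\hW$ acts freely on the non-constant tuples of $W$.

\medskip
In this section we assume that we are in one of the following two cases, and define the \textbf{small} subsets of $S$ accordingly.
\begin{enumerate}[label=(\alph*)]
\item $S$ is finite, has at least two elements and is not a join. The small subsets are the proper subsets.\label{case:fin}
\item $S$ is infinite. The small subsets are those of diameter at most $2$ in $\Lambda$.\label{case:inf}
\end{enumerate}
In both cases, singletons and joins are small, subsets of small sets are small, and the small sets have bounded cardinality. A tuple in $W$ is \textbf{confined} if its support is small. The confined tuples span a $\hW$-invariant subcomplex $\sK_*(W)$ of $\sC_*(W)$.

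\begin{thm}\label{thm:fhi}
There is a $\hW$-equivariant chain map $\fhi_*\colon \sC_*(W)\to\sK_*(W)$ which is the identity on $\sK_*(W)$ and such that $\fhi_n$ is bounded for all $n\neq 1$.
\end{thm}

As in~\cite{Mineyev}, the main task is to choose paths for which triangles have bounded area. We write $[x,y]$ for the set of vertices lying on geodesics from $x$ to $y$ in the Cayley graph.

\begin{prop}\label{prop:paths}
There are a constant $C$ and a $\hW$-equivariant family of chains $q(x,y)\in\sK_1(W)$ with integer coefficients, for $x,y\in W$, with the following properties. We have $\del q(x,y)=y-x$, we have $\|q(x,y)\|\leq 1$ if $(x,y)$ is confined, and
$$\|q(x,y)+q(y,z)-q(x,z)\|\leq C \kern5mm\text{whenever } y\in[x,z].$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:fhi}]
Let $Q\subseteq W$ be a finite median subalgebra and let $\sK_*(Q)$ be spanned by the confined tuples in $Q$. We claim that $\sK_*(Q)$ has no homology in positive degrees.

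The set $Q$ is the vertex set of a CAT(0) cube complex $Q^\square$. Let $Q'$ be the subcomplex formed by the cubes whose vertex set has small support. Consider the non-empty sets $Q\cap wW_T$ with $T$ small; they are convex in $Q$. The full simplices on these sets cover the simplicial complex of confined subsets of $Q$, and the convex subcomplexes that they span cover $Q'$. These two covers have the same nerve and all their non-empty intersections are contractible. Hence $\sK_*(Q)$ has the homology of $Q'$. Now two walls of $W$ that cut a cube of $Q^\square$ in different directions cross each other. Therefore the support of a cube of dimension at least two is a join, and $Q'$ is obtained from $Q^\square$ by removing some open edges only. It follows that $\HH_k(Q')$ injects into $\HH_k(Q^\square)=0$ for $k\geq 1$, as claimed.

\smallskip
We let $\fhi_*$ be the identity on confined tuples; this defines $\fhi_0$. Set $\bar q(x,y)=\frac12(q(x,y)-q(y,x))$ and let $\fhi_1=\bar q$ on the pairs that are not confined. Given a triple with median $m$, we apply Proposition~\ref{prop:paths} to split each of its three sides at $m$. The six resulting terms cancel because $\bar q$ is antisymmetric. Since $\fhi_1-\bar q$ is bounded, we conclude that $\fhi_1\del$ is bounded on triples. Its coefficients being half-integers, the number of vertices involved is bounded too.

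We continue by the method of support control of~\cite{MonodFlat}. Let $n\geq 2$ and suppose that for every $(n+1)$-tuple $x$ the cycle $\fhi_{n-1}\del x$ has uniformly bounded norm and a uniformly bounded number of vertices. These vertices generate a median subalgebra $Q$ of bounded size, because finitely generated free median algebras are finite. By the claim, $\fhi_{n-1}\del x$ is a boundary in $\sK_*(Q)$. There are only finitely many simplicial complexes of a given size, so it is the boundary of a chain in $\sK_n(Q)$ of uniformly bounded norm. We take this chain as $\fhi_n(x)$ for one $x$ in each orbit of non-confined tuples. These orbits are free, so we can extend by equivariance. The inductive hypothesis now holds for $n+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:paths}]
Let $\sH(x,y)$ be the set of walls separating $x$ from $y$, ordered by $h<h'$ when $h$ separates $x$ from $h'$. Two of its elements are incomparable exactly when they cross. The map $u\mapsto\sH(x,u)$ identifies $[x,y]$ with the lattice of downward closed subsets of $\sH(x,y)$, and we order $[x,y]$ in this way.

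Let $d$ be the path metric of the graph on $W$ whose edges are the confined pairs. This graph contains the Cayley graph. From now on, all distances refer to $d$. For $u,v\in[x,y]$ we have:
\begin{align}
&\text{if $u\leq v$, then $d(u,v)\leq d(x,y)$;}\label{eq:mono}\\
&\text{if $d(u,v)\geq 2$, then $u$ and $v$ are comparable.}\label{eq:thin}
\end{align}
Indeed, the gate map onto $[u,v]$ does not increase supports, and it sends $x,y$ to $u,v$ when $u\leq v$. If on the other hand $u,v$ are incomparable, then every wall in $\sH(x,u)\setminus\sH(x,v)$ crosses every wall in $\sH(x,v)\setminus\sH(x,u)$, so that the support of $\{u,v\}$ is a join. Note also that a $d$-geodesic from $x$ to $y$ can be chosen to be increasing in $[x,y]$: project it to $[x,y]$ and replace each term by the supremum of the terms up to it.

\medskip\noindent
\emph{Checkpoints.} Call a pair of walls $(h,h')$ \emph{wide} if there is a nested sequence of walls from $h$ to $h'$ whose set of labels is not small. Call it \emph{minimal} if no other wide pair lies between $h$ and $h'$ inclusively. There is an integer $D$ such that
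\begin{equation}\label{eq:dense}
\text{if $d(x,y)\geq D$, then $\sH(x,y)$ contains a wide pair, hence a minimal one.}
\end{equation}
In case~\ref{case:inf} we can take $D=2$, since two walls whose labels are at distance more than $2$ in $\Lambda$ form a wide pair. In case~\ref{case:fin} the complement graph of $\Lambda$ is connected, so it contains a walk $s_1,\dots,s_r$ visiting all of $S$. A shortest prefix of full support of a reduced word has $d$-length $2$. Thus, if $d(x,y)\geq 2r$, then a reduced word for $x^{-1}y$ contains $r$ consecutive blocks of full support. Choose in the $i$-th block a wall $h_i$ with label $s_i$. As $h_i$ and $h_{i+1}$ cannot cross, we have $h_1<\dots<h_r$. This proves~\eqref{eq:dense}.

Let $(h,h')$ be a minimal wide pair. Let $I$ be the side of $h$ away from $h'$ and $I'$ the side of $h'$ away from $h$. All vertices of $I'$ have the same gate in $I$. Otherwise some wall would cut both $I$ and $I'$; it would cross every wall of a nested sequence from $h$ to $h'$, and the labels of that sequence would lie in a join. We call this common gate $c$ the \emph{checkpoint} of $(h,h')$. Let $Z(x,y)$ be the set of checkpoints of the minimal wide pairs $h<h'$ in $\sH(x,y)$.

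For such a pair, $c$ is the element of $[x,y]$ with $\sH(c,y)=\{k : k\geq h\}$. Let $c'\in[c,y]$ be the element with $\sH(c,c')=\{k: h\leq k\leq h'\}$. Once $h$ is removed from this set, no wide pair remains, so that~\eqref{eq:dense} gives
\begin{equation}\label{eq:short}
d(c,c')\leq D.
\end{equation}
Since a checkpoint depends on its pair of walls only, $Z(u,v)\subseteq Z(x,y)$ whenever $u\leq v$ in $[x,y]$.

\medskip\noindent
\emph{Counting checkpoints.} We first bound $|Z(x,y)|$ in terms of $m=d(x,y)$. Choose $x=x_0\leq\dots\leq x_m=y$ with each $(x_{i-1},x_i)$ confined. The number of labels occurring in $\sH(x,y)$ is then bounded in terms of $m$. For each minimal wide pair $h<h'$, choose a saturated chain from $h$ to $h'$ whose set of labels is not small. This chain is not contained in any $\sH(x_{i-1},x_i)$. Hence some $x_i$ splits it into an initial part $h\leq\dots\leq k$ in $\sH(x,x_i)$ and a final part $k'\leq\dots\leq h'$ in $\sH(x_i,y)$. Since $k'$ covers $k$, these two walls are dual to consecutive edges of some geodesic. As they do not cross, their labels are not adjacent. We record the index $i$, the labels of $h,k,k',h'$, and the set of labels of each of the two parts.

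Suppose that two minimal wide pairs have the same record. Walls with non-adjacent labels are comparable, so the initial part of either chain followed by the final part of either chain is again a chain, with the same set of labels. The two first walls are comparable because they have the same label, and so are the two last walls. Combining the larger first wall with the smaller last wall, we obtain a wide pair lying within both of the given pairs. By minimality, these coincide. Thus $|Z(x,y)|$ is at most the number of possible records, which is bounded in terms of $m$.

It follows that there is a function $\nu$ such that, for all $x,y$, all $v\in[x,y]$ and all integers $\rho\geq 0$,
\begin{equation}\label{eq:count}
\big|\{c\in Z(x,y) : d(c,v)\leq\rho\}\big|\leq\nu(\rho).
\end{equation}
Indeed, choose $v_-\leq v\leq v_+$ at distance $\rho+D+2$ from $v$, taking $v_-=x$ or $v_+=y$ if there is no such point. By~\eqref{eq:mono} and~\eqref{eq:thin}, every element of $[x,y]$ within distance $\rho+D$ of $v$ lies in $[v_-,v_+]$. By~\eqref{eq:short}, the checkpoints counted in~\eqref{eq:count} therefore belong to $Z(v_-,v_+)$.

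\medskip\noindent
\emph{Ordering the checkpoints.} We use a variant of the slices of Rips--Sela~\cite{RS}. For $c\in Z(x,y)$, set
$$\hgt(c)=|\{b\in Z(x,y): b<c\}|,\qquad P_{x,y}(c)=\sup\{b\in Z(x,y): \hgt(b)\leq\hgt(c)\}.$$
The points $P_{x,y}(c)$, together with $x$ and $y$, form a totally ordered subset $\Sigma(x,y)$ of $[x,y]$. Since $b>c$ implies $\hgt(b)>\hgt(c)$, the point $P_{x,y}(c)$ is the supremum of $c$ and of some checkpoints $b$ incomparable with $c$. These are at distance $1$ from $c$ by~\eqref{eq:thin}, so that
$$d(c,P_{x,y}(c))\leq\nu(1).$$
Moreover, if $b,c$ are incomparable, then a checkpoint which is below exactly one of them is incomparable with the other. Thus $\hgt(b)-\hgt(c)$, and hence $P_{x,y}(c)$, is determined by the checkpoints within distance $2$ of $c$.

Consecutive elements $u<v$ of $\Sigma(x,y)$ are at distance less than $D+2\nu(1)+4$. Otherwise~\eqref{eq:mono} and~\eqref{eq:dense} would provide a checkpoint $c\in[u,v]$ at distance at least $\nu(1)+2$ from both $u$ and $v$. Then~\eqref{eq:mono} and~\eqref{eq:thin} would give $u<P_{x,y}(c)<v$.

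Choose equivariantly a $d$-geodesic for every ordered pair of distinct vertices, and view it as an element of $\sK_1(W)$. We define $q(x,y)$ to be the sum of these geodesics over the pairs of consecutive elements of $\Sigma(x,y)$. If $(x,y)$ is confined, then $Z(x,y)$ is empty and $\|q(x,y)\|\leq 1$.

\smallskip
Finally, let $y\in[x,z]$, so that $[x,y]$ and $[y,z]$ are sublattices of $[x,z]$. Consider $c\in Z(x,z)$ with $d(c,y)\geq D+4$, and $b\in Z(x,z)$ within distance $2$ of $c$. Let $b'$ be associated to $b$ as in~\eqref{eq:short}. By~\eqref{eq:thin}, the points $c,b,b'$ are comparable with $y$, and by~\eqref{eq:mono} they all lie on the same side of $y$. If they are below $y$, then $b\in Z(x,y)$. As this holds for all such $b$, including $c$, we have $P_{x,z}(c)=P_{x,y}(c)$. If they are above $y$, then likewise $P_{x,z}(c)=P_{y,z}(c)$.

At most $\nu(D+4)$ checkpoints escape this argument. Hence the two totally ordered sets $\Sigma(x,z)$ and $\Sigma(x,y)\cup\Sigma(y,z)$ differ in a bounded number of elements, and thus in a bounded number of consecutive pairs. Each such pair contributes a path of bounded length, which completes the proof.
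\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
The theorem results from two independent propositions. In the first, $\Lambda$ and $\pi$ are as at the beginning of Section~\ref{sec:confined}, but $S$ may be any finite or infinite vertex set. The action of $\hW$ on $W$ induces an action on $\Omega(W)$.

\begin{prop}\label{prop:null}
Let $G<\hW$ be a subgroup of finite index and let $n\geq 2$. Every class of zero seminorm in $\HH_n(G,\RR)$ has zero image in $\HH_n(\sC_*(\Omega(W))_G)$.
\end{prop}

The second is a homological variant of the vanishing theorem for amenable covers of~\cite{Sauer}.

\begin{prop}\label{prop:L2}
Let $M$ be a closed oriented aspherical $n$-manifold. Let $G=\pi_1(M)$ act on a contractible simplicial complex $E$ in such a way that the stabiliser of each simplex is amenable and fixes it pointwise.

If the image of $[M]$ in $\HH_n(E/G,\RR)$ is zero, then all $L^2$-Betti numbers of $M$ vanish.
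\end{prop}

We first deduce that, \emph{for $G$ virtually compact special and $n\geq 2$, every class $\alpha\in\HH_n(G,\RR)$ of zero seminorm lies in the kernel of~\eqref{eq:can}}. By~\cite[\S6]{HW}, some finite index subgroup of $G$ is a retract of a finite index subgroup of a finitely generated right-angled Artin group. The latter has finite index in a right-angled Coxeter group by~\cite{DJ}. We thus have subgroups $G_0<G$ and $G_1<W$ of finite index, with $\Lambda$ finite, such that $G_0$ is a retract of $G_1$. The transfer $\alpha_0\in\HH_n(G_0,\RR)$ of $\alpha$ has zero seminorm, and so does its image $\alpha_1\in\HH_n(G_1,\RR)$. The stabilisers of points of $\Omega(W)$ in $G_1$ are finitely generated abelian groups, so there is a $G_1$-map $\Omega(W)\to\Omega(G_1)$. Proposition~\ref{prop:null} therefore shows that $\alpha_1$ is in the kernel of~\eqref{eq:can} for $G_1$. Now~\eqref{eq:can} is natural for group homomorphisms, and the composition $G_1\to G_0\to G$ sends $\alpha_1$ to $[G:G_0]\,\alpha$. This proves the assertion.

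\medskip
Let now $M$ be as in Theorem~\ref{thm:main}, with $\|M\|=0$. The invariants under consideration are multiplicative in finite covers and the case of the circle is clear. We can thus assume that $M$ is oriented and of dimension $n\geq 2$. Put $G=\pi_1(M)$. For a $G$-set $\Omega$, let $E(\Omega)$ be the order complex of the poset of non-empty finite subsets of $\Omega$. It is contractible, and barycentric subdivision gives an equivariant chain map from $\sC_*(\Omega)$ to its simplicial chains. If $G$ is virtually compact special, then $E(\Omega(G))$ has virtually abelian stabilisers, and the above assertion allows us to apply Proposition~\ref{prop:L2} to it.

Suppose that $M$ is a Davis manifold built from $(N,L)$. Let $\pi=\pi_1(N)$ and let $\Lambda$ be the $1$-skeleton of the lift of $L$ to the boundary of the universal cover of $N$. Then $G$ has finite index in $\hW$, see~\cite[\S11.1]{DavisBook}. By Proposition~\ref{prop:null}, the class $[M]$ vanishes in $\HH_n(E/G,\RR)$ for $E=E(\Omega(W))$. However, each $x\in W$ is a coset of the trivial subgroup and thus defines a vertex of $E$, whose stabiliser $G_x$ need not be amenable.

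Let $E'$ be the full subcomplex on all the other vertices. It is contractible, being the order complex of a directed poset. By~\eqref{eq:stab} its stabilisers lie in $W$, and hence they are virtually abelian. The link of $x$ is a contractible subcomplex of $E'$, on which $G_x$ acts freely since $G_x\cap W$ is trivial. By excision,
$$\HH_{n+1}(E/G,E'/G;\RR)\ \cong\ \bigoplus_{x\in G\backslash W}\HH_n(G_x,\RR).$$
This is zero, because $G_x$ is the fundamental group of a finite cover of $N$, which is an aspherical $n$-manifold with non-empty boundary. Therefore $[M]$ vanishes already in $\HH_n(E'/G,\RR)$, and Proposition~\ref{prop:L2} applies to $E'$. It remains to prove the two propositions.

\begin{proof}[Proof of Proposition~\ref{prop:null}]
Let $G_0<G$ be a normal subgroup of finite index of $\hW$. For a finite set $T\subseteq S$, write $A(T)=\sC_*(\Omega(W_T))$ and let $\bar A(T)$ be its complex of coinvariants under $G_0\cap W_T$. We use a bar for the composition of a map with $A(T)\to\bar A(T)$. A linear map $\theta$ from a normed complex to $A(T)$ is \textbf{tame} if, in each degree, $\bar\theta$ sends the unit ball to a bounded subset of a finite-dimensional subspace.

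If $T=T_1*T_2$, then $W_T=W_{T_1}\times W_{T_2}$, and multiplying cosets gives a map $\Omega(W_{T_1})\times\Omega(W_{T_2})\to\Omega(W_T)$. The Eilenberg--Zilber shuffle map then provides chain maps
$$\sC_*(W_{T_1})\otimes\sC_*(W_{T_2})\longrightarrow\sC_*(W_T),\qquad A(T_1)\otimes A(T_2)\longrightarrow A(T).$$
These products are bounded, associative and graded commutative. The second one descends to $\bar A(T_1)\ot\bar A(T_2)\to\bar A(T)$, so a product of tame maps is tame.

\medskip\noindent
\emph{The inductive statement.} Our aim is a tame equivariant chain map $\sC_*(W_T)\to A(T)$. In order to handle joins, we replace $\sC_*(W_T)$ by a resolution that is strictly multiplicative. For each finite $T\subseteq S$, we construct a graded free $\RR[W_T]$-module $B^\circ(T)$ with a basis, an equivariant differential $\del$ on
\begin{equation}\label{eq:B}
B(T)=\bigoplus_{U\subseteq T}\RR[W_T]\otimes_{\RR[W_U]}B^\circ(U),
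\end{equation}
and $W_T$-equivariant chain maps $p\colon B(T)\to\sC_*(W_T)$ and $\theta\colon B(T)\to A(T)$. We use the $\ell^1$-norm on $B(T)$. We take $B^\circ(\varnothing)=\RR$ in degree zero, and all other $B^\circ(T)$ will vanish in degree zero. Thus $B_0(T)=\RR[W_T]$, and there $p(x)=x$ and $\theta(x)=\{x\}$. The requirements are as follows.
\begin{enumerate}[label=(\roman*)]
\item For $U\subseteq T$, the inclusion $B(U)\subseteq B(T)$ commutes with $\del$, $p$ and $\theta$.\label{it:incl}
\item If $T=T_1*T_2$, then $B^\circ(T)=B^\circ(T_1)\otimes B^\circ(T_2)$, the complex $B(T)$ is $B(T_1)\otimes B(T_2)$, and $p,\theta$ are the shuffle products of the maps on the factors.\label{it:prod}
\item The maps $\del$ and $p$ are bounded, $\theta$ is tame, and the augmented complex $B(T)$ has a bounded contracting homotopy.\label{it:bdd}
\end{enumerate}
We argue by induction on $|T|$. Since $\pi$ permutes the non-empty finite subsets of $S$ freely, we can treat one $T$ in each orbit and transport the result, so that the whole family is $\pi$-equivariant.

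If $T$ is a join, then it is uniquely the join of subsets that are not joins, namely the components of the complement graph on $T$. We take the product over these subsets, with the usual sign rule. Then~\ref{it:incl} and~\ref{it:prod} follow from associativity and commutativity, and~\ref{it:bdd} is inherited by products.

\smallskip
Suppose now that $T\neq\varnothing$ is not a join. Let $B'$ be the sum of the terms with $U\neq T$ in~\eqref{eq:B}. By induction and equivariance, $\del$, $p$ and $\theta$ are already defined on $B'$. The map $\theta$ is tame on $B'$, since $W_T$ acts on $\bar A(T)$ through a finite group. We define $B(T)$ to be the mapping cylinder of $p\colon B'\to\sC_*(W_T)$. That is,
$$B^\circ(T)=sB'\oplus\sC_*(W_T),\qquad \del(sb)=p(b)-b-s\del b,$$
where $s$ raises the degree by one. We extend $p$ by zero on $sB'$ and by the identity on $\sC_*(W_T)$. The cylinder retracts onto $\sC_*(W_T)$ by a bounded homotopy, so it has a bounded contracting homotopy. It remains to extend $\theta$. If $|T|=1$, then $B(T)$ is finite-dimensional in each degree and any equivariant extension will do. One exists because $B^\circ(T)$ is free and $A(T)$ is acyclic.

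\medskip\noindent
\emph{Retracting the cylinder.} Let $|T|\geq 2$. The graph induced on $T$ falls under case~\ref{case:fin}, and $p(B')\subseteq\sK_*(W_T)$. There are a bounded equivariant chain map $j\colon\sK_*(W_T)\to B'$, equal to the identity in degree zero, and a bounded equivariant map $k\colon B'\to B'$ with
$$\del k+k\del=jp-\mathrm{Id}.$$
Both are constructed on orbit representatives by induction on the degree. If $wW_U$ is the smallest parabolic coset containing a confined tuple $x$, then $j(\del x)$ is a reduced cycle in $wB(U)$. We define $j(x)\in wB(U)$ by applying the contracting homotopy of $wB(U)$ to it. Likewise, for a basis element $b\in wB^\circ(U)$, we define $k(b)\in wB(U)$ by applying this homotopy to $jp(b)-b-k(\del b)$.

Let $\fhi$ be given by Theorem~\ref{thm:fhi} for $W_T$. Since $\fhi p=p$ on $B'$, the formulas
$$r(b)=b,\qquad r(sb)=k(b),\qquad r(x)=j\fhi(x)\qquad(b\in B',\ x\in\sC_*(W_T))$$
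define an equivariant chain map $r\colon B(T)\to B'$. Thus $\theta'=\theta r$ extends $\theta$, and it is tame in every degree other than one.

\medskip\noindent
\emph{Repairing degree one.} We claim that $\HH_1(\bar A(T))=0$. Indeed, a $(G_0\cap W_T)$-invariant $1$-cocycle on $\Omega(W_T)$ is the coboundary of some function $f$. For $g\in G_0\cap W_T$, the difference $f(g\omega)-f(\omega)$ does not depend on $\omega$, and it vanishes for $\omega=\langle g\rangle$. Hence $f$ is invariant.

The space $V=\bar\theta(B'_1)$ is finite-dimensional and $W_T$-invariant, and it contains $\bar\theta'(B_1(T))$. By the claim, there is a linear map $\lambda\colon V\to\bar A_2(T)$ with $\del\lambda v=v$ for every cycle $v\in V$. Averaging over a finite group, we can assume that $\lambda$ is $W_T$-equivariant. Let $\eta\colon B_1(T)\to A_2(T)$ be an equivariant map which vanishes on $B_1'$ and lifts $\lambda\bar\theta'$ on the free module $B^\circ_1(T)$. We let $\eta$ be zero in the other degrees and define
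$$\theta=\theta'-\del\eta-\eta\del.$$
This is an equivariant chain map. It agrees with $\theta'$ on $B'$ and in all degrees other than $1$ and $2$.

For $v\in V$, the element $v-\del\lambda v$ is a linear function of $\del v$. Hence, for $e\in B^\circ_1(T)$, the element $\bar\theta(e)$ is a linear function of $\bar\theta'(\del e)$. This shows that $\theta$ is tame in degree one. For $b$ in the unit ball of $B_2(T)$, write $\del b=e+e'$ with $e\in B_1^\circ(T)$ and $e'\in B'_1$. Then
$$\bar\eta(\del b)=\lambda\bar\theta'(e)=\lambda\big(\del\bar\theta'(b)-\bar\theta'(e')\big).$$
The argument of $\lambda$ stays in a bounded subset of $V$, since $\theta'$ is tame in degree two and on $B'$. Thus $\theta$ is tame in degree two as well, and the induction is complete.

\medskip\noindent
\emph{Conclusion.} We now obtain a $\hW$-equivariant chain map $\Theta\colon\sC_*(W)\to\sC_*(\Omega(W))$, preserving the augmentation, which is tame in degree $n$ with respect to the $G_0$-coinvariants. If $S$ is finite, the contracting homotopy of $B(S)$ yields a bounded equivariant chain map $\sC_*(W)\to B(S)$, which we compose with $\theta$. If $S$ is infinite, we are in case~\ref{case:inf}, and we let $B'$ be the sum of the modules $\RR[W]\otimes_{\RR[W_U]}B^\circ(U)$ over all small sets $U$. There are finitely many $\pi$-orbits of small sets. Therefore $\theta$ is tame on $B'$, and the construction above gives a bounded $\hW$-equivariant chain map $j\colon\sK_*(W)\to B'$, which we take to vanish on constant tuples of positive degree. We set $\Theta=\theta j\fhi$.

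Composed with an orbit map $G\to W$, the map $\Theta$ induces the canonical map from $\HH_n(G,\RR)$ to $\HH_n(\sC_*(\Omega(W))_G)$. By tameness, this map has finite-dimensional range and is bounded for the $\ell^1$-seminorm. It therefore vanishes on the classes of zero seminorm.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:L2}]
Let $X$ be the universal cover of a finite simplicial complex homotopy equivalent to $M$. After subdividing $X$, there is an equivariant simplicial map $f\colon X\to E$. By assumption, $f(X)$ lies in a cocompact invariant subcomplex $Y\subseteq E$ such that $f_*[M]=0$ in $\HH_n(Y/G,\RR)$. Let $Y^s\subseteq E^s$ be the subcomplexes of $Y$ and $E$ formed by the simplices with non-trivial stabiliser.

We use the dimension theory of modules over the group von Neumann algebra $\sN G$. Since $G$ is torsion-free, the stabilisers in $E^s$ are infinite amenable groups. Hence $\HH^G_k(EG\times E^s;\sN G)$ has dimension zero for all $k$, by a theorem of Cheeger--Gromov (\cite{CG}, \cite[Thms.~6.37 and~6.54]{Lueck}). The space $X$ is $G$-homotopy equivalent to $EG\times E$. The projection $(EG\times E,EG\times E^s)\to(E,E^s)$ induces a quasi-isomorphism between free chain complexes. The long exact sequence of the pair thus shows that the kernel of the composition
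$$\HH_k^G(X;\sN G)\longrightarrow\HH^G_k(Y,Y^s;\sN G)\longrightarrow\HH^G_k(E,E^s;\sN G)$$
has dimension zero. So does the kernel of the first arrow. The chain complexes of $X$ and of $(Y,Y^s)$ are finitely generated and free. By~\cite[Thm.~6.24]{Lueck}, the corresponding map in reduced $L^2$-homology also has a kernel of dimension zero, and is therefore injective. Passing to adjoints, we find that the pull-backs of the equivariant $\ell^2(G)$-valued $k$-cocycles on $Y$ are dense in the reduced $L^2$-cohomology $\overline{\HH}{}^k_{(2)}(X)$, for every $k$.

The scalar product of $\ell^2(G)$ defines a real-valued cup product. By Poincar\'e duality,
$$\overline{\HH}{}^k_{(2)}(X)\times\overline{\HH}{}^{n-k}_{(2)}(X)\longrightarrow\RR,\qquad(\alpha,\beta)\longmapsto\langle\alpha\smile\beta,[M]\rangle$$
is a continuous non-degenerate pairing. If $\alpha$ and $\beta$ come from $Y$, then $\alpha\smile\beta$ comes from an invariant real cocycle on $Y$, and therefore it vanishes on $[M]$. By density, the pairing is zero. We conclude that $\overline{\HH}{}^k_{(2)}(X)=0$.
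\end{proof}

\subsection*{Scholium: non-positive curvature}
Proposition~\ref{prop:L2} uses no geometric hypothesis. Gromov's conjecture thus holds for every closed oriented aspherical manifold whose fundamental class satisfies the conclusion of Theorem~\ref{thm:null}. We do not know the answer to the following question.

\smallskip
\emph{If $M$ is a closed oriented manifold of non-positive curvature with $\|M\|=0$, does $[M]$ lie in the kernel of~\eqref{eq:can}?}

\smallskip
Our argument does not cover general cubical manifolds. It relies on labels to count checkpoints, and on the fact that the group of a join is a direct product. The latter has no analogue for irreducible lattices in products of trees.

\section{Remaining proofs}
We recall the duality principle: a real homology class has zero seminorm if and only if every bounded cohomology class vanishes on it~\cite{Gromov82, Frigerio}.

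\begin{proof}[Proof of Corollary~\ref{cor:Davis}]
Suppose that $M$ is tiled by $m$ copies of $N$, and let $n=\dim N$. We can assume that $n$ is even, since the quantity in the statement will turn out to be $\chi(M)/m$ in any dimension and the same computation applies. Each $i$-simplex $\sigma$ of $L$ determines an open stratum of $\del N$, whose points lie in $2^{i+1}$ tiles before passing to the quotient. Therefore $\chi(M)/m-\chi(N)$ depends only on $L$, and can be computed by replacing $N$ with the cone on $L$. For the cone, $\chi(M)/m$ becomes the Euler characteristic of the Coxeter group of $L$, which is $1+\sum_i(-1/2)^{i+1}f_i$ by~\cite[Ch.~16]{DavisBook}. Hence
$$\chi(M)/m=\chi(N)+\sum_{i\geq 0}(-1/2)^{i+1}f_i,$$
and we apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:null}]
The stabilisers of the $G$-action on $\Omega(G)$ are abelian, hence amenable. Every bounded class therefore comes from a bounded invariant cocycle on $\Omega(G)$, see~\cite[Ch.~4]{Frigerio}. By duality, the seminorm vanishes on the kernel of~\eqref{eq:can}.

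The converse was established in Section~\ref{sec:main} for $n\geq 2$. It is clear for $n=0$. For $n=1$, the map~\eqref{eq:can} is zero because every element of $G$ fixes a point of $\Omega(G)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bounded}]
Since $\HH^n(G,\RR)$ is finite-dimensional, the bounded classes form the annihilator of the classes of zero seminorm. By Theorem~\ref{thm:null}, this is the image of the transpose of~\eqref{eq:can}. The last statement follows because~\eqref{eq:can} is defined over $\QQ$.
\end{proof}

\end{document}
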